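\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title[A Sharp Ricci Threshold]{A Sharp Ricci Threshold for Rank One Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A simply connected, nonnegatively curved $n$-manifold with injectivity radius
at least $\pi$ and Ricci curvature at least $\mu n$, where $\mu>1/6$, has the
integral cohomology ring of a sphere or a projective space in a range of
degrees proportional to $n$. The constant $1/6$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

We ask how far below quarter pinching the compact rank one symmetric spaces
remain the only topological models, if the positive lower curvature bound is
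imposed only on average. With maximal sectional curvature $1$, the complex and
quaternionic projective spaces of real dimension $n$ have injectivity radius
$\pi$ and Ricci curvature $n/4+O(1)$. We show that in low degrees nothing new
appears until the Ricci curvature drops to $n/6$, and that something new does
appear there. Two graded rings will be said to \emph{agree through degree $k$}
if their quotients by the elements of degree $>k$ are isomorphic.

\begin{theorem}\label{main}
Let $M$ be a closed simply connected Riemannian $n$-manifold with $\sec\geq0$
and $\inj\geq\pi$, and let $k$ be a positive integer. If
\[
\Ric>\frac n6+96k,
\]
then through degree $k$ the ring $H^*(M;\Z)$ agrees with the cohomology ring
of $S^\infty$, $\mathbb{CP}^\infty$ or $\mathbb{HP}^\infty$.

The coefficient $1/6$ cannot be lowered. For every $N\geq6$ the Grassmannian
of oriented $3$-planes in $\R^N$ has a metric with $0\leq\sec\leq1$,
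$\inj=\pi$ and $\Ric=n/6+1/2$, and its second homotopy group is $\Z/2$.
\end{theorem}

The three models are the classifying spaces of the trivial group, $S^1$ and
$S^3$, while the extremal examples approximate the classifying space of
$SO(3)$. The resemblance to a classifying space persists down to $n/8$.

\begin{theorem}\label{second}
Let $M$ be a closed simply connected Riemannian $n$-manifold with $\sec\geq0$
and $\inj\geq\pi$, and let $r,k\geq2$ be integers. If
\[
\Ric>\frac{r}{8r-4}\,n+8r^2k,
\]
then through degree $k$ the ring $H^*(M;\Q)$ agrees with a polynomial ring on
fewer than $r$ generators, all of even degree. Moreover, over any field, the
Betti numbers of the loop space $\Omega M$ in degrees $\leq k$ add up to at
most $(2r-1)^{r-1}$.
\end{theorem}

By Klingenberg's estimate, $\inj\geq\pi$ is automatic when $n$ is even and
$0<\sec\leq1$. For such manifolds the theorems therefore assume nothing but a
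bound on the ratio between the Ricci curvature and the maximal sectional
curvature; the sectional pinching may be arbitrarily small. In particular,
Theorem \ref{main} applies to even-dimensional $\delta$-pinched manifolds for
each $\delta>1/6$, and Theorem \ref{second} for each $\delta>1/8$, in a range
of degrees that grows linearly with $n$. Since a polynomial ring has no
nilpotent elements, we also see that for a fixed closed simply connected
manifold $X$ of positive dimension and a fixed $\delta>1/8$, no closed product
$X\times Y$ of sufficiently large even dimension is $\delta$-pinched. This
should be compared with the positively curved metric on $S^2\times S^2$ found
by Brendle and Hung \cite{BH}.

Berger \cite{Berger83} proved that in even dimensions the topological
classification of quarter-pinched manifolds extends slightly below $1/4$; see
also \cite{Durumeric}. Abresch and Meyer \cite{AM} obtained a sphere theorem
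in odd dimensions and a cohomological classification in even dimensions, with
constants that are independent of $n$ but extremely close to $1/4$. Petersen
and Tao \cite{PT}, building on the work of Brendle and Schoen \cite{BS},
classified $(1/4-\varepsilon(n))$-pinched manifolds up to diffeomorphism. All
of these results perturb the rigid case. More recently Li, Matinpour and
Petersen \cite{LMP} proved a sharp rational homology sphere theorem in which
the upper curvature bound is averaged, with $\mathbb{CP}^{n/2}$ as the
borderline case. Our hypotheses reach well past the projective spaces. On the
other hand, we obtain no diffeomorphism classification, and we do not improve
$\varepsilon(n)$ in \cite{PT}. A restriction on the degrees is unavoidable
here, as $S^{n/2}\times S^{n/2}$ has $\Ric=n/2-1$. We do not know whether
$\inj\geq\pi$ can be replaced by $\sec\leq1$ in odd dimensions, or whether a
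version of Theorem \ref{second} holds for $\Ric\geq\mu n$ with any $\mu>0$.

The classical way to obtain connectivity from curvature is to show that all
nontrivial geodesic loops have large index; see \cite{Berger58}, and
\cite{Shen}, \cite{GW} for versions involving Ricci curvature. That argument
must stop at $n/4$, where the projective spaces have loops of small index. We
use instead configurations of $m$ paths with a common initial point and a
common free endpoint. Morse theory shortens all $m$ paths at once, and a
Euclidean packing inequality then shows that two of them form a loop with a
canonical contraction. Which pair does so depends on the configuration, so the
result is a vanishing cup product on a power of $\Omega M$, as in
Lusternik--Schnirelmann theory. The Hopf algebra structure of $H^*(\Omega M)$
does the rest, and $m=4$ gives the constant $1/6$. Configurations of this kind
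were used by Nabutovsky and Rotman \cite{NR} to find short geodesic nets, and
the packing step is related to the extent estimates of Grove and Markvorsen
\cite{GM}.

Our references for standard material are \cite{CE} for comparison geometry,
\cite{Milnor} for Morse theory, and \cite{Hatcher} for algebraic topology.

\section{Proof of Theorems \ref{main} and \ref{second}}

Let $M$, $r$ and $k$ be as in Theorem \ref{second}, and put
\[
m=2r,\qquad d=\binom m2k,\qquad \ell_m=\pi\sqrt{\frac{2(m-1)}{m}}.
\]
Note that $\ell_m>\pi$. Since $k\geq2$ we have $4(d+m)\leq8r^2k$, so the
curvature hypothesis implies
\begin{equation}\label{ricci}
\Ric>\frac{\pi^2}{4\ell_m^2}\,n+4(d+m).
\end{equation}
Fix $p\in M$ and let $\Omega$ be the space of loops at $p$. Let $\Theta$ be
the space of $m$-tuples $(\sigma_0,\dots,\sigma_{m-1})$ of continuous paths
$[0,1]\to M$ that start at $p$ and have a common endpoint $q$, which is
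allowed to vary. Writing a bar for reversal, we have maps
\[
\delta_{ij}\colon\Theta\to\Omega,\qquad
\delta_{ij}(\sigma)=\sigma_i\cdot\bar\sigma_j,\qquad 0\leq i<j<m.
\]
Let $\F$ be $\Q$ or a finite prime field. The geometry enters only through the
following relation, which we prove after drawing its consequences: for any
classes $c_{ij}\in H^*(\Omega;\F)$ with degrees between $1$ and $k$,
\begin{equation}\label{relation}
\prod_{i<j}\delta_{ij}^*c_{ij}=0\quad\text{in }H^*(\Theta;\F).
\end{equation}

Since $M$ is closed and simply connected, $H=H^*(\Omega;\F)$ is a connected,
graded commutative Hopf algebra of finite type. By the theorem of Hopf and
Borel \cite{Borel}, it is, as an algebra, a tensor product of algebras with
one generator each. In characteristic $0$ these factors are exterior algebras
on generators of odd degree and polynomial algebras on generators of even
degree. In characteristic $2$ they are polynomial algebras, possibly truncated
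at a power of $2$. We fix such a decomposition and claim that
\begin{equation}\label{generators}
\begin{gathered}
\text{fewer than $r$ generators have degree $\leq k$,}\\
\text{and each such generator $a$ satisfies $a^{m-1}=0$.}
\end{gathered}
\end{equation}

To see this, restrict \eqref{relation} to the subspace
$\Omega^{m-1}\subset\Theta$ on which $\sigma_0$ is constant. Its cohomology is
$H^{\otimes(m-1)}$; let $J$ be the ideal of elements of positive degree. For
$c\in H$ of positive degree let $c_i$ be its copy in the $i$-th factor, and
set $c_0=0$. Concatenation pulls $c$ back to $c\otimes1+1\otimes c$ modulo
decomposables. A loop followed by its reverse contracts canonically, so
reversal pulls $c$ back to $-c$ modulo decomposables. Hence
\begin{equation}\label{difference}
\delta_{ij}^*c\equiv c_i-c_j\pmod{J^2}.
\end{equation}

Suppose that $a^{(1)},\dots,a^{(r)}$ are distinct generators of degree
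$\leq k$. Pass to the quotient of $H$ in which their squares and all other
generators are zero. The $(m-1)$-st tensor power of this quotient has
$r(m-1)=\binom m2$ generators, each of square zero. Thus any product of more
than $\binom m2$ elements of positive degree vanishes there, and the error
terms in \eqref{difference} contribute nothing to \eqref{relation}. Now the
complete graph on $\Z/m$ is the edge-disjoint union of the $r$ Hamiltonian
paths
\[
T_s:\quad s,\ s+1,\ s-1,\ s+2,\ s-2,\ \dots,\ s+r\qquad(1\leq s\leq r);
\]
the edges of $T_s$ are the pairs whose sum is $2s$ or $2s+1$ modulo $m$.
Choose $c_{ij}=a^{(s)}$ when $ij$ is an edge of $T_s$. If we multiply the
factors belonging to $T_s$ in the order of their distance from the vertex $0$,
each factor introduces exactly one new variable, and we get
$\pm a^{(s)}_1\cdots a^{(s)}_{m-1}$. The product in \eqref{relation} therefore
maps to $\pm\prod_s\prod_{i\geq1}a^{(s)}_i\neq0$, a contradiction.

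Suppose next that a generator $a$ of degree $\leq k$ has $a^{m-1}\neq0$. Then
$a$ has even degree or the characteristic is $2$, and $H$ maps onto
$\F[a]/(a^m)$. Choose all $c_{ij}=a$. By \eqref{difference} and a comparison
of degrees, the product in \eqref{relation} maps to the Vandermonde polynomial
$\prod_{i<j}(a_i-a_j)$. This contains the nonzero monomial
$a_1a_2^2\cdots a_{m-1}^{m-1}$ with coefficient $\pm1$, which is again a
contradiction. So \eqref{generators} holds.

Theorem \ref{second} follows. The bound on the Betti numbers of $\Omega$ is
immediate from \eqref{generators}. Over $\Q$, the generators of degree
$\leq k$ are nilpotent and so have odd degree. By the Cartan--Serre theorem,
the number of generators of degree $i$ is the rank of $\pi_{i+1}(M)$. The
minimal model of $M$ thus has fewer than $r$ generators of degree $\leq k+1$,
all of even degree. Its differential vanishes on them for reasons of parity,
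and so $H^*(M;\Q)$ is polynomial on these generators through degree $k$.

Under the hypotheses of Theorem \ref{main} we can apply \eqref{generators}
with $r=2$ and with $3k$ in place of $k$. For each $\F$ there is then at most
one generator $a$ of degree $\leq3k$, and $a^3=0$. In characteristic $0$ this
forces the degree of $a$ to be odd, and in characteristic $2$ it forces
$a^2=0$. If $M$ is $k$-connected we are done. Otherwise let $H_j(\Omega;\Z)$,
$1\leq j<k$, be the first nonzero reduced homology group of $\Omega$. If it
had torsion, then both $H^j(\Omega;\F)$ and $H^{j+1}(\Omega;\F)$ would be
nonzero for some $\F$. With only one generator available, this requires $j=1$
and $a^2\neq0$, hence characteristic $2$, which we have just excluded. Since
there is only one rational generator, it follows that $H_j(\Omega;\Z)=\Z$ and
that $j$ is odd. For every $\F$ the generator $a$ now has degree $j$ and
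square zero. Consequently $\Omega$ has the integral homology and cohomology of
$S^j$ through degree $3k$.

In total degrees $\leq3k$ the Serre spectral sequence of the path fibration
therefore has just two rows, and its total space is contractible. This shows
that $H^*(M;\Z)$ agrees through degree $3k$ with $\Z[x]$, where $x$ has degree
$j+1\leq k$. In particular $x^3$ lies in this range. The Adem relations at the
primes $2$ and $3$ now imply that $j+1$ is $2$ or $4$; see
\cite[Theorem 4L.9 and Corollary 4L.10]{Hatcher}, whose proofs use only the
degrees up to that of $x^3$. This gives the first assertion of Theorem
\ref{main}.

We turn to the proof of \eqref{relation}. For a configuration of piecewise
smooth paths write $E_i=\int_0^1|\dot\sigma_i|^2\,dt$. Given $A>0$ and an
integer $\nu>A/\pi^2$, let $B\subset\Theta$ consist of the configurations with
all $E_i<A$ whose paths are geodesics on each interval
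$[(s-1)/\nu,s/\nu]$. Each piece has length $<\pi$ and is determined by its
endpoints. So the break points and $q$ identify $B$ with an open subset of
$M^{m(\nu-1)+1}$, on which the $E_i$ are smooth. Let
\[
S=\{\sigma\in B: E_i<\ell_m^2\text{ for all }i\}.
\]
We will show that the product in \eqref{relation} vanishes on $S$, and that
every map from a finite complex of dimension $\leq d$ to $\Theta$ is homotopic
to a map into $S$, for suitable $A$ and $\nu$. The product has degree $\leq d$,
so it then evaluates to zero on every homology class, and \eqref{relation}
follows.

Let $\sigma\in S$. Cut $\sigma_i$ at $x_i=\sigma_i(1/2)$ into halves
$\sigma_i'$ and $\sigma_i''$. By the Cauchy--Schwarz inequality their lengths
satisfy
\[
L(\sigma_i')^2+L(\sigma_i'')^2\leq\frac{E_i}2<\frac{m-1}m\,\pi^2.
\]
Thus $\sigma_i'$ lies in the open ball $B(p,\pi)$ and $\sigma_i''$ lies in
$B(q,\pi)$. The vectors $u_i=\exp_p^{-1}(x_i)$ and $w_i=\exp_q^{-1}(x_i)$ of
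length $<\pi$ depend continuously on $\sigma$, and
$e_i=(u_i,w_i)\in T_pM\oplus T_qM$ satisfies $|e_i|^2<\pi^2(m-1)/m$. Therefore
\[
\sum_{i<j}|e_i-e_j|^2=m\sum_i|e_i|^2-\Bigl|\sum_ie_i\Bigr|^2
<\binom m2\,2\pi^2,
\]
and $S$ is covered by the open sets
$U_{ij}=\{\sigma\in S:|e_i-e_j|^2<2\pi^2\}$.

We claim that $\delta_{ij}$ is null-homotopic on $U_{ij}$. Let $\alpha$ be the
image under $\exp_p$ of the segment from $u_i$ to $u_j$, and $\beta$ the image
under $\exp_q$ of the segment from $w_i$ to $w_j$. Both paths run from $x_i$
to $x_j$. Since $\sec\geq0$ and $\inj\geq\pi$, Rauch's comparison theorem
shows that the exponential maps do not increase lengths on balls of radius
$\pi$. On $U_{ij}$ we obtain
\[
L(\alpha)+L(\beta)\leq|u_i-u_j|+|w_i-w_j|\leq\sqrt2\,|e_i-e_j|<2\pi,
\]
so $\alpha$ and $\beta$ both lie in $B(x_i,\pi)$. Two paths in a ball
$B(x,\pi)$ with the same endpoints are homotopic, with fixed endpoints, by
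linear interpolation in $T_xM$, and this homotopy is continuous in $x$ and in
the paths. We apply it three times to the loop
$\sigma_i'\cdot(\sigma_i''\cdot\bar\sigma_j'')\cdot\bar\sigma_j'$, which is a
reparametrization of $\delta_{ij}(\sigma)$. With center $q$ we replace the
middle part by $\beta$. With center $x_i$ we replace $\beta$ by $\alpha$. The
whole loop now lies in $B(p,\pi)$, and with center $p$ we contract it. This
proves the claim. It follows that on $S$ each class $\delta_{ij}^*c_{ij}$
lifts to $H^*(S,U_{ij};\F)$. Their product lifts to $H^*(S,S;\F)=0$, and so
vanishes on $S$.

It remains to deform a map $f\colon Z\to\Theta$ into $S$, where $Z$ is a
finite complex of dimension $\leq d$. By \eqref{ricci} and compactness we can
choose $\ell\in(\pi,\ell_m)$ so that
\begin{equation}\label{tau}
\Ric>\tau n+4(d+m),\qquad\text{where }\tau=\frac{\pi^2}{4\ell^2}.
\end{equation}
Take a smooth unbounded function $\phi\colon\R\to[0,\infty)$ that vanishes on
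$(-\infty,\ell^2]$ and has $\phi'>0$ on $(\ell^2,\infty)$, and set
$F=\sum_i\phi(E_i)$. After subdividing $[0,1]$ and replacing short arcs by
minimal geodesics, we may assume that $f$ is a continuous family of
configurations of broken geodesics. Choose $A$ with $\phi(A)>\max F\circ f$,
and refine the subdivision so that $\nu>A/\pi^2$. Then $f$ maps into $B$, and
$\{F\leq b\}\subset B$ is compact for each $b<\phi(A)$.

We show that every critical point $\sigma\in B$ of $F$ with $F(\sigma)>0$ has
index $>d$. Call $\sigma_i$ \emph{long} if $E_i>\ell^2$; at least one path is
long. Varying the interior break points shows that each long path is a smooth
geodesic, of length $L_i>\ell$. Let $T_i$ now denote its unit tangent. For
$v\in T_qM$ let $v_i(t)$ be the parallel field along $\sigma_i$ with
$v_i(1)=v$, and define a quadratic form on $T_qM$ by
\[
K_i(v)=2\int_0^1\sin^2(\pi t/2)\,
\langle R(v_i,T_i)T_i,v_i\rangle\,dt.
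\]
Its trace is an average of Ricci curvatures, and we claim that
\begin{equation}\label{bound}
0\leq K_i(v)\leq4|v|^2.
\end{equation}
The lower bound is $\sec\geq0$. For the upper bound we may take $v$ to be a
unit vector perpendicular to $T_i$. Extend $\sigma_i$ to a complete geodesic
parametrized by arclength $s$, and let $\kappa(s)\geq0$ be the sectional
curvature of the plane spanned by $T_i$ and $v_i$. Every segment of length
$\pi$ is minimizing, so its index form is nonnegative. This gives
\[
\int_{s_0}^{s_0+\pi}\kappa(s)\sin^2(s-s_0)\,ds\leq\frac\pi2
\qquad\text{for all }s_0.
\]
Integrating over $s_0\in[-\pi,L_i]$ we find
$\int_0^{L_i}\kappa\,ds\leq L_i+\pi$. Hence
$K_i(v)\leq2(L_i+\pi)/L_i\leq4$, which is \eqref{bound}.

Let $K$ be the average of the forms $K_i$ over the long paths, with weights
proportional to $\phi'(E_i)$. Its eigenvalues are at most $4$ by
\eqref{bound}, and its trace exceeds $\tau n+4(d+m)$ by \eqref{tau}. So more
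than $d+m$ of its eigenvalues exceed $\tau$. There is consequently a subspace
$V\subset T_qM$ of dimension $>d$, perpendicular to all the long paths, such
that $K(v)>\tau|v|^2$ for all nonzero $v\in V$.

Given $v\in V$, move the endpoint $q$ along the geodesic with velocity $v$,
move each break point $\sigma_i(t)$ of a long path along the geodesic with
velocity $\sin(\pi t/2)v_i(t)$, and leave the other break points fixed. This
defines a curve in $B$ whose velocity $\tilde v$ depends linearly and
injectively on $v$. The paths that are not long contribute nothing to the
second derivative of $F$, since $\phi'$ and $\phi''$ vanish at their energies.
For a long path $dE_i(\tilde v)=0$, because $v$ is perpendicular to it.
Moreover, the energy of the varied broken geodesic is at most that of the
curve $t\mapsto\exp_{\sigma_i(t)}(\varepsilon\sin(\pi t/2)v_i(t))$, with
equality at $\varepsilon=0$. The second variation formula thus gives, for
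$v\neq0$,
\begin{align*}
\operatorname{Hess}F(\tilde v,\tilde v)
&\leq\sum_{\sigma_i\text{ long}}\phi'(E_i)
\Bigl(\frac{\pi^2}4|v|^2-L_i^2K_i(v)\Bigr)\\
&\leq\ell^2\bigl(\tau|v|^2-K(v)\bigr)\sum_{\sigma_i\text{ long}}\phi'(E_i)<0.
\end{align*}
So the index is $>d$.

By Sard's theorem there are regular values $\eta<b$ of $F$ with
$0<\eta<\phi(\ell_m^2)$ and $\max F\circ f<b<\phi(A)$. A $C^2$-small
perturbation supported in the interior of the compact set $F^{-1}[\eta,b]$
makes $F$ a Morse function there, and all its critical points in this set
still have index $>d$ (see \cite[Lemma 22.4]{Milnor}). Hence $\{F\leq b\}$ is
obtained from $\{F\leq\eta\}$, up to homotopy, by attaching cells of dimension
$>d$. By cellular approximation $f$ is homotopic to a map into
$\{F\leq\eta\}\subset S$. This establishes \eqref{relation}.

Finally we check the examples. The Grassmannian of oriented $3$-planes in
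$\R^N$, $N\geq6$, has dimension $n=3(N-3)$. It is the base of a principal
$SO(3)$-bundle whose total space is a $2$-connected Stiefel manifold, so it is
simply connected and has $\pi_2=\Z/2$. In particular its third integral
cohomology group is nonzero. The symmetric metric $\operatorname{tr}(X^tX)$ on
$\operatorname{Hom}(\R^3,\R^{N-3})$ has $\Ric=N-2$, and its sectional
curvatures range over $[0,2]$ (see \cite{Wong}). After doubling the metric
they range over $[0,1]$, and $\Ric=(N-2)/2=n/6+1/2$. The injectivity radius is
then $\pi$, because in a compact simply connected symmetric space the cut
locus coincides with the first conjugate locus \cite{Crittenden}. If $1/6$
were replaced by any smaller coefficient, these manifolds would satisfy the
hypotheses of Theorem \ref{main} with $k=3$ for all large $N$, and would
violate its conclusion. Both theorems are now proved.

\end{document}
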